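\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newcommand{\Pf}{\noindent{\bf Proof}:\quad}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\ }
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fD}{\mathfrak D}
\begin{document}

\title{The First Eigenvalue of a Random Belyi Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

How far from $1/4$ is the first eigenvalue of a random Belyi surface, and on which side of $1/4$ does it lie? We answer both questions for the model of Brooks and Makover \cite{BM}.

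In this model one picks a random oriented $3$-regular graph on $2n$ vertices and glues ideal triangles according to it. The result is a cusped hyperbolic surface $S^O$. Its conformal compactification $S^C$ has genus about $n/2$. The main theorem of \cite{BM} gives a constant $C>0$ with $\Prob_n[\lambda_1(S^C)\ge C]\to1$. The best bound so far is due to Shen and Wu \cite{SW}, who replace $C$ by $1/4-O(1/\log n)$. They ask whether $\Prob_n[\lambda_1\ge1/4]$ tends to a limit strictly between $0$ and $1$.

Let $a_1>a_2>\cdots$ be the Airy point process of the Gaussian orthogonal ensemble (GOE), and let $F_1$ be the Tracy--Widom distribution function of $a_1$ \cite{TW}. Put
$$T=(\pi^2n/2)^{1/3}.$$
In \S1 we cut off the Laplacian of $S^O$ very high in the cusps. This gives an operator with discrete spectrum $0=\mu_0\le\mu_1\le\cdots$. Our technical result is:

\begin{Th}\label{tech} Fix $j\ge1$. As $n\to\infty$:
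\begin{description}
\item{(a)} The vector $\big(T^2(\frac14-\mu_i)\big)_{1\le i\le j}$ converges in law to $(a_1,\dots,a_j)$.
\item{(b)} $T^2(\lambda_j(S^C)-\mu_j)\to0$ in probability.
\end{description}
\end{Th}

The main theorem follows at once.

\begin{Th}\label{main} As $n\to\infty$:
\begin{description}
\item{(a)} For every real $x$,
$$\Prob_n\Big[\lambda_1(S^C)\ge\frac14-x\Big(\frac2{\pi^2n}\Big)^{2/3}\Big]\to F_1(x).$$
\item{(b)} $\Prob_n[\lambda_1(S^C)>1/4]\to F_1(0)=0.8319\ldots$
\item{(c)} For every $j$, the vector $\big(T^2(\frac14-\lambda_i(S^C))\big)_{1\le i\le j}$ converges in law to $(a_1,\dots,a_j)$.
\end{description}
\end{Th}

Part (a) is the sharp form of the eigenvalue bound of \cite{BM}: we have $\Prob_n[\lambda_1\ge1/4-\eps_n]\to1$ if and only if $n^{2/3}\eps_n\to\infty$. Part (b) answers the question of \cite{SW} for this model.

For regular graphs, the Tracy--Widom law is due to Huang, McKenzie and Yau \cite{HMY}. Hide, Macera and Thomas \cite{HMT} predicted it for surfaces, and proved polynomial rates in two other models. The closest work is that of He, Sun and Wu \cite{HSW} on the Weil--Petersson model. They compute the limiting mean number of eigenvalues in $(0,1/4]$ by reducing the trace formula to walks which cover a trivalent graph twice.

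We arrive at the same walks, which come from random matrix theory \cite{Ok,FS}. We also borrow the centering of the random matching and the removal of tangled walks from Friedman \cite{Fr} and Bordenave \cite{Bo}. The additional difficulty here is the cusps. A geodesic of length $T$ can cross every triangle of $S^O$, and the effect of compactification must be shown to be $o(n^{-2/3})$.

We write ``w.h.p.'' for ``with probability tending to $1$'', and $e(x)=e^{2\pi ix}$. The letters $c,C$ denote positive constants which may change from line to line.

\section{The Cut-Off Laplacian}

In this section, we define the $\mu_j$ and give a trace formula for them.

Let $\Omega$ be the set of $N=6n$ half-edges. The orientation is a permutation $\tau$ of order $3$, which we may keep fixed. The edges form a uniformly random perfect matching $\sigma$. Put
$$L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad R=\begin{pmatrix}1&0\\1&1\end{pmatrix},\quad I=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
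Then $PSL(2,\mathbb Z)$ acts on $\Omega$ by the permutation matrices $\rho(L)=\tau\sigma$, $\rho(R)=\tau^{-1}\sigma$, $\rho(I)=\sigma$. Vectors are rows, and matrices and transfer operators act on the right. Let $\Pi$ be the matrix with all entries $1/N$, and let $\rho_0=(1-\Pi)\rho$. Let $Q_L,Q_R$ be the projections onto the vectors fixed by $\rho(L),\rho(R)$.

A function on $S^O$ is a function $f:\mathbb H\to\mathbb C^\Omega$ with $f(gz)\rho(g)=f(z)$. The height $y$ of a point of $S^O$ is measured in the standard fundamental domain. The cusps are the orbits $\fa$ of $L$. The width of a cusp is $|\fa|$, and the number of cusps is $l$. We use the following known facts.

\begin{Th}\label{known} The following hold w.h.p.
\begin{description}
\item{(a)} {\rm\cite{GM}} $l\le\log^2n$.
\item{(b)} {\rm\cite{SW}} $S^O$ is connected and has no spectrum in $(0,1/4-C/\log n)$.
\item{(c)} {\rm\cite{Br,BM}} The systole of $S^C$ is at least $c$. Given $\eps>0$, there is a constant $L_0$ such that the horocycles of length $L_0$ bound disjoint cusp neighborhoods, outside which the metrics of $S^O$ and $S^C$ agree within a factor $1+\eps$.
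\end{description}
\end{Th}

Put $H=n^{10}$. Consider functions on $S^O$ whose constant Fourier terms in the cusps are discarded above height $H$, both from the $L^2$ norm and from the Dirichlet integral. The resulting operator is the {\em cut-off Laplacian}, a Neumann version of the pseudo-Laplacian of \cite{CdV}. Its eigenvalues are the $\mu_j$. Its eigenfunctions extend to eigenfunctions of $\Delta$ on $S^O$ whose constant terms have derivative $0$ at $y=H$. By Neumann bracketing, at most $n^C(1+x)$ of the $\mu_j$ lie below $x$.

Write $s=1/2+\kappa$. The matrix $E(z)$ of Eisenstein series has constant term $y^sQ_L+y^{1-s}\Phi(s)$, where
\begin{equation}\label{Phi}
\Phi(s)=B(s)\sum_g|c_g|^{-2s}Q_L\rho(g)Q_L,\qquad B(s)=\int_{\mathbb R}(1+t^2)^{-s}dt.
\end{equation}
Here $g$ runs over the nontrivial double cosets of $\langle L\rangle$, and $c_g$ is the lower left entry. With $Z$ the Selberg zeta function of $S^O$, set
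$$h(s)=\frac{1-s}{s}H^{1-2s},\qquad \Xi(s)=Z(s)\det(1+h(s)\Phi(s)).$$

\begin{Lm}\label{trace} Up to a constant multiple of $\kappa$, and with $\digamma$ the digamma function,
\begin{multline*}
2\kappa\sum_{j\ge0}\Big(\frac1{\mu_j-s(1-s)}-\frac1{\mu_j+1}\Big)\\
=\frac{\Xi'}{\Xi}(s)-2n\kappa\,\digamma(s)+\sum_\fa\Big(\log\frac H{2|\fa|}-\digamma(s+\tfrac12)+\frac1s\Big).
\end{multline*}
\end{Lm}

\Pf Let $\re s>1$, and let $\mathcal G$ be the Green's function of $S^O$. Inspection of constant terms shows that the cut-off Laplacian has Green's function
$$\mathcal G(z,z')-\frac h{2\kappa}E(z)^t(1+h\Phi)^{-1}E(z').$$
We subtract the Green's function of $\mathbb H$, integrate over the diagonal with the constant terms discarded above $H$, and multiply by $2\kappa$. By Selberg's evaluation of the hyperbolic and parabolic classes \cite[Ch.~10]{Iw}, the first term gives
$$\frac{Z'}Z(s)+\sum_\fa\Big(\log\frac H{2|\fa|}-\digamma(s+\tfrac12)+\frac1{2\kappa}\Big)-\frac{H^{-2\kappa}}{2\kappa}\tr\Phi.$$
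By the Maass--Selberg relation \cite[Ch.~6]{Iw}, the second gives
$$-h\tr\Big[(1+h\Phi)^{-1}\Big(\frac{H^{2\kappa}-H^{-2\kappa}\Phi^2}{2\kappa}+2\Phi\log H-\Phi'\Big)\Big].$$
The two traces are taken on the range of $Q_L$, and together contribute $\frac d{ds}\log\det(1+h\Phi)-\frac{l(1-s)}{2\kappa s}$. The Green's function of $\mathbb H$ accounts for $-2n\kappa\,\digamma(s)$. \qed

\section{Words and the Transfer Operator}

In this section, we write $\Xi$ as a Fredholm determinant.

A word $w$ in $L,R$ splits into maximal {\em runs} of equal letters, of lengths $j_1,\dots,j_k$, separated by {\em turns}. Let $q(w)$ be the denominator of the continued fraction $[0;j_1,\dots,j_k]$. This is also the largest entry of the matrix $w$. Put $b(w)=1/q(w)$. We use the following elementary facts.
\begin{itemize}
\item $q(ww')\le2q(w)q(w')$. If $w$ and $w'$ meet at a turn, then $q(ww')\ge q(w)q(w')$. In particular $q\ge\prod j_i$ and $q\ge2^{(k-1)/2}$.
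\item There are $O(x^2)$ words with $q\le x$, and they have $O(x^2\log^2x)$ letters in total.
\item For each $k$, the sum of $b(w)^2$ over the words with $k$ runs is at most $4$.
\end{itemize}

Let $\mathcal H$ be the Bergman space of $\{\re z>-3/5,\ |z|<3\}$. Put
$$(fP_j)(z)=(z+j)^{-2s}f(1/(z+j)),\qquad P_w=P_{j_1}\cdots P_{j_k}.$$
For bounded $s$ and nonempty $w$, the trace norm of $P_w$ is $O(q(w)^{-2\re s})$. If $k$ is even and $w$ has translation length $\ell$, then $\tr P_w=e^{-\kappa\ell}/(2\sinh(\ell/2))$.

Take two copies of $\mathcal H\otimes\mathbb C^\Omega$, labelled $L$ and $R$. For $\re s>1/2$, let $\cL$ map the copy $R$ to the copy $L$ by $\sum_jP_j\otimes\rho(L^j)$, and symmetrically. Then $\det(1-\cL)=Z(s)$ \cite{Ma,CM}. Let $\Theta$ send $f$ to the constant $f(0)$. Define $\cL^H$ in the same way as $\cL$, with the block
$$\sum_{j\ge1}P_j\otimes\rho(L^j)-\tfrac12h(s)B(s)\,\Theta\otimes Q_L$$
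and its analogue for $R$.

\begin{Lm}\label{det} $\det(1-\cL^H)=\Xi(s)$. \end{Lm}

\Pf Let $\re s>1$. The perturbation has rank $2l$, so the ratio $\det(1-\cL^H)/Z$ equals $\det(1+\frac12hB\mathcal A)$. Here $\mathcal A$ has the four blocks $\sum_wq(w)^{-2s}Q\rho(w)Q'$, with $Q,Q'\in\{Q_L,Q_R\}$. The word $w$ begins and ends with letters different from those of $Q$ and $Q'$, and may be empty if $Q\ne Q'$.

Identify the ranges of $Q_R$ and $Q_L$ by $\sigma$. The double cosets in (\ref{Phi}) correspond to the rationals modulo $1$. Each of these has exactly one continued fraction of even length and one of odd length. Hence every block equals $\Phi/B$, and the ratio is $\det(1+h\Phi)$. \qed

\section{The Random Matching}

In this section, we prove three lemmas on $\sigma$.

A {\em path} with word $w$ enters a vertex by a half-edge $x$, leaves by $x\tau$ or $x\tau^{-1}$ according to the first letter, crosses an edge, and so on. It goes from its first entry half-edge to its last exit half-edge. Each run follows a cusp, forwards or backwards. A run {\em wraps} if it is longer than the width of its cusp. Its {\em extent} is the smaller of its length and that width.

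\begin{Def} Given $\delta>0$, a partial matching is {\em good} if the following holds for every set $\Sigma$ of at most $n^{0.34}$ vertices. The matrix whose $(x,x')$ entry is $\sum b(w)^{1-\delta}$, summed over the paths from $x$ to $x'$ inside $\Sigma$ with all runs of length at most $n$, has norm at most $n^{C_1\delta}$.
\end{Def}

A subset of a good matching is good.

\begin{Lm}\label{good} There is an absolute constant $C_1\ge2$ such that, for every small $\delta$, the matching $\sigma$ is good w.h.p.
\end{Lm}

\Pf Call a path {\em reduced} if no run wraps, and {\em tiny} if $q\le n^{0.001}$. When edges are revealed one at a time, a {\em collision} is a new edge leading to a vertex already seen.

The paths from a given half-edge with $q\le n^{0.01}$ use $O(n^{0.02})$ edges. They produce two collisions with probability $o(1/n)$. So w.h.p.\ each such neighborhood has at most one cycle. Then two given half-edges are joined by $O(\log n)$ reduced tiny paths, and a tiny path has at most one run on a cusp of width at most $n^{0.002}$. Note also that every word can be cut at turns into $O(1+\log q/\log n)$ {\em blocks}, each tiny or a single run.

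\step{Counting paths.} Put $\Lambda=n^{0.35}$. We claim that w.h.p.\ any $x,x'$ are joined by at most $\log^Cn$ reduced paths with $q\le3\Lambda$.

A word with at most $n^{0.28}$ letters is tested by following it from $x$. Any other word has the form $w_1L^jw_2$ or $w_1R^jw_2$, with at most $n^{0.15}$ choices for $(w_1,w_2)$. We test all $j$ at once by following $w_1$ from $x$, then $w_2$ backwards from $x'$, then $3\Lambda$ steps of the run.

Suppose that boundedly many tests of one kind have been made. If the next finds a path from $x$ to $x'$ with a new edge, it produces a collision. Summed over the choice of the next test, the probability of this is at most $C\Lambda^2n^{0.28}\log^2n/N$ for the first kind and $Cn^{0.15}\Lambda^2/N$ for the second. Both are $O(n^{-0.01})$. So w.h.p., for all $x,x'$, some $300$ tests of each kind reveal all the paths in question. As $\Lambda^2/N\le n^{-0.3}$, w.h.p.\ every set of $600$ tests produces boundedly many collisions.

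The paths thus lie in a graph with boundedly many branch vertices. Cut a path into blocks and trim each block to its first and last branch vertices. The rest of the path is forced, and each trimmed block has $O(\log n)$ choices. This proves the claim.

\step{Reduced paths.} Let $\beta=1-O(\delta)$. Let $\mathcal M$ be the sum of $b^\beta$ over the reduced paths inside $\Sigma$, and $\mathcal M_0$ its part with $q\le\Lambda$. A word with $q\le x$ moves the point $2i$ by at most $2\log x+C$. Consider integration over balls of such a radius, with $x\le\Lambda$. By Theorem \ref{known}(b), it has norm $xn^{o(1)}$ on functions of mean zero, and it has norm $O(x^2)$ on constants. Apply it to functions supported near the copies of $2i$ which belong to $\Sigma$. The matrix counting paths with $q\le x$ then has norm at most $xn^{o(1)}+Cx^2|\Sigma|/n$. So $\|\mathcal M_0\|\le n^{C\delta}$.

If $q(w)>\Lambda$, let $w_1$ be the longest initial sequence of runs with $q(w_1)\le\Lambda$. The next run has length at least $J=\lceil\Lambda/(2q(w_1))\rceil$. Cutting before any one of its first $J$ letters leaves a prefix with $q\le3\Lambda$, and a suffix $w_2$ with $b(w)\le b(w_1)b(w_2)$. Averaging over these cuts gives, entrywise,
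$$\mathcal M\le\mathcal M_0+C\Lambda^{-\beta}\mathcal N\mathcal M,$$
where $\mathcal N$ counts the prefixes. By the claim, $\|\mathcal N\|\le n^{0.34}\log^Cn$. Hence $\|\mathcal M\|\le n^{C\delta}$, first for words of bounded length and then for all words.

\step{Wrapping.} Lengthening a run from $j$ to $j'$ multiplies $q$ by at least $j'/(3j)$. So allowing a run of length $j$ on $\fa$ to wrap multiplies the total weight by at most $1+Cn^\delta(j/|\fa|)^{1/2}$. By the first part of the proof, the product of these factors over a block is at most $n^{2\delta}$. Over a whole path it is at most $(nq)^{C\delta}$, and we are back in the reduced case. \qed

The next lemma is a form of the cancellation used in \cite{Bo}.

\begin{Lm}\label{cancel} Let $A$ be a partial matching, and let $e_1,\dots,e_t$ be pairs of distinct half-edges, disjoint from each other and from $A$. If $|A|+t\le N/20$, then
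$$\Big|\E\Big[\prod_i(\sigma_{e_i}-1/N)\ \Big|\ A\subset\sigma\Big]\Big|\le N^{-t}\Big(C\,\frac{|A|+\sqrt{tN}}N\Big)^t.$$
\end{Lm}

\Pf Let $\zeta$ be a chi-square variable with $N-2|A|+1$ degrees of freedom. Any $j$ of the pairs lie in $\sigma$ with conditional probability $\prod_{i<j}(N-2|A|-1-2i)^{-1}=\E\zeta^{-j}$. So the expectation equals $\E(\zeta^{-1}-N^{-1})^t$. Now apply Cauchy--Schwarz, using $\|N-\zeta\|_{2t}\le2|A|+C\sqrt{tN}$ and $\|\zeta^{-1}\|_{2t}\le2/N$. \qed

\begin{Lm}\label{return} Let $Y=n^{1-\eta}$, with $\eta>0$ fixed. Condition on a partial matching with at most $n^{1/2}$ edges and cycle rank at most $m$. Let $x_1,\dots,x_t$, with $t\le n^{1/2}$, be distinct unmatched half-edges.
\begin{description}
\item{(a)} Let $t$ be bounded and $J_i\le CY$. The probability that, for each $i$, a run leaving by $x_i$ meets $\{x_1,\dots,x_t\}$ again within $J_i$ steps is at most $C^{m+1}\prod_i(J_i/N)^{1/2}$.
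\item{(b)} The probability that boundedly many given runs of length at most $2Y$ pass through all the $x_i$ is at most $C^{m+t+1}(Y/N)^{t/2-C}$.
\end{description}
\end{Lm}

\Pf We follow runs, revealing edges as they are needed. An {\em arc} is a maximal run along revealed edges, and its two ends are unmatched half-edges. An arc is {\em marked} if it contains some $x_i$, possibly as an end, or if it is the arc being followed. A half-edge is {\em lonely} if it is both ends of one arc. Such an arc is a whole boundary component of the revealed ribbon graph, and does not bound a tree. So initially at most $2m$ half-edges are lonely.

A step matches the current half-edge to a random half-edge $z$. Call it {\em rare} if $z$ is lonely, or is an end of a marked arc, or lies within two places of the current half-edge along the boundary. Only a rare step can increase the number of lonely half-edges, and by at most $2$. A step which is not rare takes the run along an unmarked arc to its end, so that no $x_i$ is met. After $j$ rare steps, the next step is rare with probability at most $C(m+t+j+1)/N$. So $j$ rare steps occur among $CY$ steps with probability at most $e^{m+t+1}(CY/N)^j$.

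In (b), each start and each rare step leads to the matching of at most two of the $x_i$. Hence there are at least $t/2-C$ rare steps.

In (a), the same estimate allows us to assume that there are boundedly many rare steps. Take the $x_i$ in order of increasing $J_i$. If $x_i$ is still unmatched, follow its run until it first meets the set again. This requires a rare step, and has probability at most $C(m+1)J_i/N$. It matches at most one further unmatched $x_{i'}$, and $J_i\le(J_iJ_{i'})^{1/2}$. Multiplying these bounds gives (a). \qed

\section{Closed Walks}

In this section, we prove the basic moment estimate. Fix an integer $p$ and $\eta\in(0,0.1]$. We then choose a small $\eps=\eps(p)$, a small $\delta$, and an arbitrary constant $u$, in this order. Unless stated otherwise, constants in exponents of $n$ do not depend on $\delta$ or $u$. Put
$$V=\lceil Tn^\eps\rceil,\qquad Y=n^{1-\eta},\qquad k_*=T(\log n)^{0.6}.$$

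A {\em closed word} is a cyclic sequence of $k$ runs. Each junction is a turn or a {\em stop}, and there are at most two stops. At a stop the two letters may be equal. Without stops, $b$ is the reciprocal of the trace. Otherwise it is the product of the values of $b$ between stops.

A {\em walk} $\gamma$ gives each letter of a closed word an entry half-edge $x$ and the exit half-edge $x\tau^{\pm1}$. At a stop, the exit equals the next entry. Elsewhere, the exit and the next entry form a {\em link}, which may be any pair of half-edges.

The {\em cost} of a run of length $j$ is $\min(1,(j-1)/V)$, and costs are added over runs. Give a run the factor $\omega=j^\delta$ if it wraps, and $\omega=V^{\delta\cdot\rm cost}\le j^\delta$ otherwise. Put
$$b^*=b\prod\omega\le b^{1-\delta},\qquad \beta(\gamma)=b^*\,e^{-(k/T)^{5/3}}\,T^{-2\,\#\rm stops}.$$

\begin{Def} An {\em admissible sum} is a random variable
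$$X=\sum_\gamma c(\gamma)\prod_{e\ \rm inside\ a\ run}\sigma_e\prod_{e\ \rm at\ a\ turn}(\sigma_e-1/N)$$
with deterministic coefficients $|c(\gamma)|\le C\beta(\gamma)/k$. The walks have a distinguished first run, runs of length at most $2Y$, cost at most $u$, and $k\le uk_*$. The sum is {\em singular} if each walk in it has a run which wraps or is longer than $n^{1/2}$.
\end{Def}

For a closed word $w$ without stops, the sum over all its walks with $c=1$ is $\tr\rho_0(w)$.

Expanding the last product labels each turn link as {\em real} (factor $\sigma_e$) or {\em phantom} (factor $-1/N$). Links inside runs are real. Let $K^*(\gamma)$ consist of the links which occur inside a run, or occur at least twice as real links. Let $\tilde X$ be the sum over those labelled walks for which $K^*(\gamma)$ is a good partial matching. If $\sigma$ is good, then $\tilde X=X$.

\begin{Th}\label{walks} Let $X_1,\dots,X_{p'}$ be admissible, with $p'\le p$.
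\begin{description}
\item{(a)} $|\E\prod\tilde X_i|\le Cn^{C\delta}$.
\item{(b)} If $X_1$ is singular, then $|\E\prod\tilde X_i|\le Cn^{-c}$.
\end{description}
\end{Th}

\Pf We expand over tuples of labelled walks $\gamma_i$.

\step{Step 1: Cancellation.} Call a turn link {\em isolated} if its two half-edges are distinct and belong to no other occurrence of a link in the tuple. Its label affects neither the coefficients nor the sets $K^*(\gamma_i)$. We sum over these labels by Lemma \ref{cancel}, and then take absolute values. Each isolated link now counts as a phantom with an additional factor
$$\theta=(Y/N)^{1/8}.$$
Because of the factor $1/k$, we may count walks up to rotation, with weight $\beta$.

\step{Step 2: The graph of a tuple.} Call a run {\em long} if its extent exceeds $V$. There are boundedly many long runs. Let $K$ be the graph formed by the turn links, the links of the runs which are not long, and the vertices carrying stops. It has $O(V)$ vertices. Let $A$ be the set of its links which are real in one of these occurrences.

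A long run not contained in $A$ is a {\em bridge}. The half-edges by which it first leaves $A$ and last re-enters $A$ are {\em ports}. We ignore the part between these two when counting passages through $K$.

The {\em degree} of a vertex counts ends of links, ports, and half-edges carrying a stop. It is at least $2$. A vertex is {\em special} if it has degree at least $3$ or carries a port or a stop. It is {\em terminal} if it is special, has degree $2$, and meets exactly one link. The special vertices, $v$ in number, divide $K$ into $m$ chains of links, which we now call {\em edges}. There may also be at most $p$ {\em circles}, that is, components with no special vertex.

The {\em multiplicity} of an edge or circle is the number of passages through it. A phantom occurring where the multiplicity is at least $2$ is {\em extra}. The word of an edge consists of the letters at its interior and terminal vertices. The edge is {\em straight} if this word has no turn. Otherwise it is {\em bent}, and its word consists of two {\em end runs}, of lengths $i,i'$, with a {\em body} between them, possibly empty.

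The link at a terminal port is a turn link. So its edge is either bent with $i=1$ at that end, or straight with one letter.

\step{Step 3: Probabilities.} Each link of $K$ contributes a factor $1/N$, either as a phantom or through $\Prob[A\subset\sigma]\le CN^{-|A|}$. Each extra phantom contributes at most a further $N^{-1/2}$. Including the choice of its position, this is at most $n^{-1/7}$.

Consider a turn in the word of an edge or circle of multiplicity $1$. Its link is isolated unless a bridge uses one of its half-edges. In that case the bridge passes through a half-edge, at one of the two adjacent vertices, which is unmatched in $A$ and is not a port. Each such half-edge serves at most two turns.

Given $\sigma$ and the two ends of a bridge, let $d$ be the distance along the cusp between its ports. Its possible lengths $j$ lie in a progression whose terms and difference are at least $\max(V,d)$. So $\sum\omega/j\le Cn^\delta\log n/(V+d)$.

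Suppose that there are $r$ ports, and that $t$ of the above turns are not isolated. Split each $V+d$ into dyadic ranges, and apply Lemma \ref{return} to the ports together with the half-edges just found, of which there are at least $t/2$. We use (a) if $t$ is below a large constant, and (b) otherwise. The expectation of $\prod V/(V+d)$ on this event is then at most $C^{m+t+1}(V/N)^{r/2}\theta^t$, times $\log n$ for each bridge.

Up to symmetries, the edges can be attached to the special vertices in at most $(3v)^{2m}/(v!\,m!)\le C^{m+1}m^{m-v}$ ways. Given the words of the edges, each vertex of $K$ can be placed in at most $N$ ways. The degrees of the special vertices add up to $2m+r+\sum_x{\rm st}(x)$, where ${\rm st}(x)$ counts the half-edges at $x$ carrying stops. Since $N\asymp T^3$, the total factor, including $T^{-2\#\rm stops}$, is at most
\begin{equation}\label{count}
C^{m+1}m^{m-v}\;T^{-m}\,n^{\eps r/2}\prod_{x\ \rm special}T^{3-\deg x-{\rm st}(x)}.
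\end{equation}
In addition, there is a factor $C\theta$ for each turn in a word of multiplicity $1$, a factor $n^{-1/7}$ for each extra phantom, and a factor $n^\delta V^{-1/2}$ for each end of each bridge. The last replaces the weight of the bridge.

\step{Step 4: Cutting the walks.} We leave circles aside until Step 5. The {\em middle} of a bent edge is its body together with the bounding turn links. A {\em site} is a middle, a link at a non-terminal special vertex, or a stop. Every turn lies in a site. We cut the following passages through sites out of the walks:
\begin{itemize}
\item three passages through each middle, or all of them if there are fewer; these are the {\em essential} cuts;
\item the stops, and the sites at both ends of each bridge;
\item each passage of $\gamma_j$ having a turn link which is a phantom or lies outside $K^*(\gamma_j)$;
\item one passage with a turn, in any walk not yet cut.
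\end{itemize}
Apart from extra phantoms, the third rule applies at most $p$ times at each site. This is because two passages of $\gamma_j$ without phantoms put the site in $K^*(\gamma_j)$.

There remain bridges and other paths, which we call {\em pieces}. The pieces of $\gamma_j$ lie in a good subgraph of $K$ made of sites, end runs and straight edges. We fix these subgraphs, in $C^m$ ways. As all cuts are at turns or stops, $b^*$ is at most the product of its values on bodies, pieces and bridges.

Give each essential cut the weight $b^*({\rm body})(ii')^{-1/2}$. To compensate, multiply each piece or bridge between directed cuts $x,x'$ by $\sqrt{i_xi_{x'}}$. Here $i_x$ is the length of the adjacent end run if $x$ is essential, and $1$ otherwise. Let $M_j(x,x')$ be the resulting total weight of the possible pieces of $\gamma_j$. This matrix has $O(m+1)$ rows, and
\begin{equation}\label{norm}
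\|M_j\|\le Cn^{C_1\delta}.
\end{equation}
Indeed, removing fewer than $i_x/2$ letters from the beginning of a piece and fewer than $i_{x'}/2$ from its end does not decrease $b$. Averaging over these removals bounds $M_j(x,x')$ by twice an entry of the matrix in Definition 3.1, taken between the normalized indicators of two half-runs. These indicators have bounded overlap, which gives (\ref{norm}).

\step{Step 5: Summing over words.} Runs in bodies and circles do not wrap, and for such runs $\sum_j(\omega^2-1)j^{-2}\le n^{\delta}/V$. Expand $\prod(1+(\omega^2-1))$ and cut at the selected runs. This shows that $\sum b^{*2}\le C$, summed over bodies with any given number $k\le uk_*$ of runs. Also $\sum_j\omega/j\le n^{2\delta}$. So an edge contributes at most the following, before the factor $1/T$ assigned to it in (\ref{count}):
\begin{center}
\begin{tabular}{ll}
straight & $2$ for each length;\\
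bent, multiplicity $1$ & $C\theta\sum(ii')^{-1/2}$;\\
bent, multiplicity $2$ & $C\sum(ii')^{-1}$ for each number of turns;\\
bent, multiplicity $\ge3$ & $C$.
\end{tabular}
\end{center}
A circle with $k$ turns contributes at most $(Cn^{2\delta}\theta)^k$, $C/k$ or $Ce^{-ck}$, according as its multiplicity is $1$, $2$ or more. So each circle gives a factor $O(\log n)$.

\step{Step 6: Many edges.} Suppose $m\ge n^{2\eps}$. We sum over the sequences of cuts using (\ref{norm}). Bridges and stops cost at most $n^{C'}$, where $C'$ may depend on $u$. The lengths and numbers of turns in the table add up to $O(V)$. So at the price $C^m$ we may weight each of them, say $i$, by $e^{-im/V}$. Then each edge contributes at most $(CV/m)\log^2n$. As $m-v\ge m/3-C'$, the total is at most
$$n^{C'}(m/N)^{m/3}(n^{C\delta}V/m)^m\le n^{C'}n^{-\eps m/4}.$$
The sum over these $m$ is smaller than any power of $n$.

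\step{Step 7: Few edges.} Suppose $m<n^{2\eps}$. Call a special vertex {\em regular} if it has degree $3$, has no port or stop, and all its edges are bent, of multiplicity $2$ and without extra phantoms. There we make only the essential cuts. Three pieces pass through such a vertex, one for each pair of edge ends, and at most one of them is a single run. We use their weights directly, in place of the factors $1/i$ in the table. The sum over the three end runs is then at most
\begin{equation}\label{vertex}
C\sum(i_1i_2)^{-3/2+2\delta}\,i_3^{-2+2\delta}\le C.
\end{equation}

Call a special vertex {\em defective} unless it is regular, or is terminal with a bent edge of multiplicity at most $2$ and without extra phantoms. Each of the following features, at a vertex $x$ or on one of its edges, saves a factor $n^{-1/30}$ or better.
\begin{description}
\item{(i)} $\deg x+{\rm st}(x)\ge4$. The saving is then at least $n^{-\deg x/12}$.
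\item{(ii)} An extra phantom.
\item{(iii)} A bent edge of multiplicity at least $3$.
\item{(iv)} A straight edge with fewer than $n^{0.2}$ letters.
\item{(v)} An end run shorter than $n^{0.2}$, at a non-terminal end of an edge of multiplicity $1$.
\item{(vi)} A {\em sharp} end of a run. This means that the run has extent at least $n^{0.1}i$ and ends at a site with $i\le n^{0.1}$. Here $i$ is the length of the adjacent end run if the site is a middle, and $i=1$ otherwise.
\end{description}
For (i)--(v), this is read from (\ref{count}) and the table. At a terminal port, the factor $Tn^{\eps/2}$ combines with one bridge end to give $T^{1/2}n^\delta$, so (iv) still saves. For (vi), we cut at both ends of the run. If it is not a bridge, its possible lengths lie in a progression with terms and difference at least $\max(n^{0.1}i_x,i_{x'})$. So its entry in $M_j$ is at most $Cn^{\delta-0.05}$. If it is a bridge, the sharp end retains the factor $(i_x/V)^{1/2}$.

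We claim that every defective vertex $x$ has one of these features. If (i)--(v) fail, then $x$ is a non-terminal vertex with a port, or it is adjacent to a straight edge or end run with at least $n^{0.2}$ letters.

In the first case, follow a bridge from the port into $K$. It has a sharp end at once, unless it continues more than $n^{0.1}$ steps along an edge. In that case the first link of this edge belongs to $K$, so it occurs at a turn or inside a run which is not long. The run along this edge in that occurrence cannot leave by the port. So it has a sharp end at $x$.

In the second case, follow a run along the given stretch towards $x$. It has a sharp end, unless it passes through $x$ and continues more than $n^{0.1}$ steps along a second edge. Then take a passage through the third edge end at $x$. It joins one of these two stretches with a turn at $x$: either it uses a different corner, or its link shares a half-edge with a real link and is therefore a phantom. This gives a sharp end, and proves the claim.

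Terminal ports which are not defective also save. With multiplicity $2$, the factor $Tn^{\eps/2}$ and the two bridge ends give $n^{2\delta-\eps/2}$. With multiplicity $1$ they give $T^{1/2}n^\delta$, in place of $\sum i^{-1/2}\le CV^{1/2}$. If both ends of such an edge are terminal, its total factor is $C\theta n^{2\delta}$. Otherwise its other end is defective.

We now sum over the walks, one cut after another. A piece not at a regular vertex costs a row sum of $M_j$, which is at most $C(m+1)n^{C_1\delta}$. For the $m'$ bent edges of multiplicity $2$, the damping factor in $\beta$ gives
$$T^{-m'}\sum_{k_1,\dots,k_{m'}\ge1}e^{-c(\sum k_e/T)^{5/3}}\le C^{m'}(m')^{-2m'/5}.$$
A defective vertex $x$ causes losses of at most $n^{C\eps\deg x}$, with $C$ depending only on $p$. They come from its pieces, its ports, the table, the missing factors $m^{-2/5}$, and the excess of $m-v$ over $m/3$. A feature serves at most two vertices. So for small $\eps$, each defective vertex keeps a net saving $n^{-c\deg x}$. Each extra phantom pays for its own piece.

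Bridges and stops are bounded in number, so their powers of $m$ are absorbed in $C^m$. Beyond this, each costs at most $n^{C\delta}$. For a bridge, the factor $V^{-1/2}$ at either end pays for this, unless it has already been used at an essential cut, a sharp end or a terminal port. A bridge goes from an end run to a port directly or along straight edges, so these uses occur only at defective vertices and terminal ports. There are at most $4\deg x$ of them at a vertex $x$, and the saving at $x$ pays for them.

Apart from circles, the tuples with $m$ edges therefore contribute at most
\begin{equation}\label{final}
C^{m+1}m^{-m/15},
\end{equation}
times $n^{C\delta}$ if there are stops, and times $n^{-c}$ if there is a port or a defective vertex. This proves (a).

For (b), the distinguished run either is a bridge, or wraps around a cusp contained in $K$. Such a cusp consists of straight edges. So there is a port or a defective vertex. \qed

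\section{Large Cusps}

In this section, we show that $\Xi'/\Xi$ is close to a multiple of an admissible sum. Take $p\ge2$ and $Y=n^{0.9}$, and put $\kappa_0=T^{-1}(\log n)^{0.45}$. Assume $|\kappa|\le1$ and $\re\kappa\ge\kappa_0/4$. For nonempty words with $k\le2k_*$ runs,
\begin{equation}\label{Pw}
\|P_w\|_1\le C\,b(w)\,e^{-2(k/T)^{5/3}}e^{-\kappa_0k/10}.
\end{equation}

From now on, transfer operators are restricted to the range of $1-\Pi$. Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Write
$$\cL^H=\cL^Y+\cV,$$
where $\cL^Y$ is $\cL$ with $P_j$ replaced by $\chi(j/Y)P_j$. Below, $P_w$ includes these factors.

On the eigenspace where $\rho(L)$ or $\rho(R)$ equals $e(\phi)$, with $|\phi|\le1/2$, the corresponding block of $\cV$ is an operator $\cV(\phi)$ on $\mathcal H$. We have $P_j=j^{-2s}\Theta+O(j^{-2})$. Both $\sum(1-\chi(j/Y))j^{-2s}$ and $\frac12hB$ equal $1/(2\kappa)+O(\log n)$, so the poles cancel at $\phi=0$. Any other $\phi$ has $|\phi|\ge1/N$, and we sum by parts. For every fixed $j$, this gives
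\begin{equation}\label{V}
\|\cV(\phi)\|_1\le C_j\,(1+Y|\phi|)^{-j}\log n.
\end{equation}
A {\em window} is the spectral projection of $\rho(L)$ or $\rho(R)$ for an interval $|\phi-\phi_0|\le n^\delta/Y$. By (\ref{V}), $\cV=\cE'\cV\cE+O(n^{-100})$, where $\cE,\cE'$ act on the two copies by the appropriate windows centered at $0$.

For an integer $\nu$, let $v_{\fa,\nu}$ be a unit vector supported on $\fa$ with $v_{\fa,\nu}\rho(L)=e(-\nu/|\fa|)v_{\fa,\nu}$. Let $Q_\nu$ be the projection onto the span of those with $|\fa|\le Y/10$. We associate the letter $L$ with it.

\begin{Lm}\label{HS} Let $A_2$ be the identity or a window, and let $A_1$ be the identity, a window or $Q_\nu$. Let $M=\sum_wM_w\otimes A_1\rho_0(w)A_2$, where
$$\|M_w\|_{HS}\le Cb(w)e^{-2(k/T)^{5/3}}.$$
The words are nonempty, with runs of length at most $Y$, bounded cost, and $k\le2k_*$. Their first and last letters differ from the letters, if any, of $A_1$ and $A_2$. If $A_1=Q_\nu$, then $M_w$ may depend on the width of the cusp. Then $\E[1_{\sigma\ \rm good}\|M\|_{HS}^2]$ is at most
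$$CT^4n^{C\delta},\qquad CT^2n^{-c},\qquad Cn^{-c},$$
according as two, one or none of the $A_i$ are the identity. In the first case $b$ may be replaced by $b^*$, computed as if no run wraps.
\end{Lm}

\Pf A window is dominated by a Fej\'er kernel $\sum_{|i|<Y}c_i\rho(L^i)$, or its analogue for $R$, with $|c_i|\le Cn^\delta/Y$. On the cusps of width $d$, the projection $Q_\nu$ is a combination of the $\rho(L^i)$ with $d+2<i\le2d+2$, with coefficients of modulus $1/d$. So $\|M\|_{HS}^2$ is bounded by a sum of traces of closed words. Each follows $w$ forwards and $w'$ backwards, with a stop and a run of length $|i|$ at each of the two junctions.

If $|i|\le2$, we keep the stop. Relative to the weight $\beta$, it costs $T^2$ for the identity, and $CT^2n^\delta/Y\le n^{-0.2}$ for a window.

If $|i|\ge3$, the letters on the two sides of the stop agree. Writing $|$ for a stop, we remove it by one of the identities $L|L=R$ and $LL|L|LL=R$, or their mirror images. These follow from $\tau^3=\sigma^2=1$. Only boundedly many letters change. So $b(w)b(w')$ is at most $b$ of the new word, times $C|i|$ for each such junction.

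We sum over the possible positions of this junction in a given walk. For a window, the runs of length at most $n^{1/2}$ contribute $Cn^{1/2+\delta}/Y$ in total, as the cost is bounded. There are boundedly many longer runs. They contribute $Cn^\delta$, and give a singular sum. For $Q_\nu$, the run wraps, so the sum is singular and the width can be read from the walk. The number of wrapping runs is at most $C\prod\omega$.

The lemma now follows from Theorem \ref{walks} for two factors, and Cauchy--Schwarz. For words with no turn, the walks compute $\tr\rho$ in place of $\tr\rho_0$. This changes the result by at most $Cn^{3\delta}$, times $n^\delta/Y$ for each window. \qed

Let $\mathcal W$ be the set of words, including the empty word, of cost at most $1000/\delta$ and with at most $k_*$ runs. Let $G_0$ be the part of the series $\sum_j(\cL^Y)^j$ indexed by $\mathcal W$, and put
$$D(s)=-\tr\Big(G_0\,\frac d{ds}\cL^Y\Big).$$
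Let $\mathcal R$ be the union of the segments $[\kappa_0,1/2]$ and $\kappa_0+i[-T^{-1}\log n,\,T^{-1}\log n]$.

\begin{Lm}\label{inv} W.h.p., for all $\kappa\in\mathcal R$:
\begin{description}
\item{(a)} $G=(1-\cL^Y)^{-1}$ exists, and $\|G-G_0\|\le n^{-90}$.
\item{(b)} $(1-\cL^H)^{-1}$ exists and has norm at most $n^3$, and $\|\cE(1-\cL^H)^{-1}\|\le Tn^{-c}$.
\item{(c)} $\frac d{ds}\log\det(1-\cL^H)=D(s)+O(Tn^{-c'})$, where $c'=c'(\delta)>0$.
\end{description}
\end{Lm}

\Pf The operators below are holomorphic in $\kappa$, and $\mathcal R$ is covered by $O(\log n)$ discs of radius $\re\kappa/10$. By subharmonicity and Markov's inequality, bounds in expectation thus give uniform bounds w.h.p.\ on the doubled discs, with a logarithmic loss.

We have $G_0(1-\cL^Y)=1-\mathcal B$, where $\mathcal B$ is the sum over the words which leave $\mathcal W$ with their last run. Such a word has $b\le V^{-1000}b^*$, or else $k>k_*$ and $e^{-\kappa_0k/10}\le n^{-300}$. By (\ref{Pw}) and Lemma \ref{HS}, $\|\mathcal B\|\le n^{-100}$ and $\|G_0\|\le n$. This gives (a).

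The same lemma gives $\|\cE G\|\le Tn^{-c}$, and bounds the Hilbert--Schmidt norm of the nonempty words in $\cE G_0\cE'$ by $n^{-c}$. For the empty word, let $\cE_L,\cE_R$ be the two windows. Since $\cE_R=\sigma\cE_L\sigma$ and $I=L^{-1}RL^{-1}$,
$$\|\cE_L\cE_R(1-\Pi)\|_{HS}=\|\cE_L\rho_0(R)\cE_L\|_{HS}\le n^{-c}.$$
With (\ref{V}), it follows that $\|\cE G\cE'\|$ and $\|\cE G\cE'\cV\|_{HS}$ are at most $n^{-c}$. As $1-\cL^H=(1-\cL^Y)(1-G\cV)$, a Neumann series gives (b), and
$$\log\det(1-G\cV)=-\tr(G\cV)+O(n^{-c}).$$

Define $\cV'$ like $\cV$, with $n^{1-\delta}$ in place of $Y$. At most $2Nx+l$ eigenvalues of $\rho(L)$ have $|\phi|\le x$. So $\|\cV'\|_1\le n^{2\delta}$, and $|\tr(G\cV')|\le Cn^{2\delta-c}$. Finally, $\tr(G_0(\cV-\cV'))$ is a singular admissible sum for $\eta=\delta$. Indeed its last run has cost $1$, so it has boundedly many possible positions in a given walk. By Theorem \ref{walks}(b), applied with a smaller $\delta$, this trace is $O(n^{-c'})$. Cauchy's estimate gives (c). \qed

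It remains to restore the range of $\Pi$. Its factor in $\Xi$ is $Z_1(1+h\varphi_1)$, where $Z_1,\varphi_1$ are the zeta and scattering functions of the modular surface. It is classical that $Z_1$ has a simple pole at $1/2$, a simple zero at $1$, and no zeros between them. Also $\frac{1-s}s\varphi_1$ is holomorphic near $[1/2,1]$ and equals $-1$ at $1/2$. So for large $n$ the only zero of this factor on $[1/2,1]$ is the simple one at $1$. Its logarithmic derivative is $O(\log n)$ on the vertical segment of $\mathcal R$.

\section{The Airy Process}

In this section, we prove Theorem \ref{tech}(a). Put
$$g_\alpha(t)=(4\pi\alpha)^{-1/2}e^{-t^2/4\alpha},\qquad w_\alpha=(2\sqrt\pi\,\alpha^{3/2})^{-1}.$$
A {\em diagram} $\fD$ is a disjoint union of cubic multigraphs and circles, with $p$ labelled, oriented, non-backtracking closed walks which together cover each edge exactly twice. Give the edges and circles lengths $t_e>0$, and let $t_i$ be the length of the $i$-th walk. Define
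$$\mathcal I(\alpha_1,\dots,\alpha_p)=\sum_\fD\frac1{|{\rm Aut}\,\fD|}\int\prod_it_i\,g_{\alpha_i}(t_i)\prod_{\rm edges}dt_e\prod_{\rm circles}\frac{dt_e}{t_e}.$$
The next lemma is the orthogonal version of a computation in \cite{Ok}; compare \cite{FS}.

\begin{Lm}\label{airy} $\E\prod_i\big(\sum_je^{\alpha_ia_j}-w_{\alpha_i}\big)=\mathcal I(\alpha_1,\dots,\alpha_p)$.
\end{Lm}

\Pf Let $\mathbf M$ be a GOE matrix of size $M$, scaled so that its limiting spectrum is $[-1,1]$. Let $k=\lfloor\alpha M^{2/3}\rfloor$. The mixed moments of $\frac12\tr(\mathbf M^{2k}+\mathbf M^{2k+1})$ converge to those of $\sum e^{\alpha a_j}$ \cite{So}. Wick's formula writes them as sums over gluings of rooted polygons. The weight is $M^{\rm vertices-edges}$, times $2^{-P-1}$ for each polygon with $P$ sides.

A polygon glued into a tree contributes $w_\alpha$ in the limit. In the other components, remove all dangling trees. A rooted face of remaining length $\ell$ arises in $\binom P{(P-\ell)/2}$ ways, for the one $P\in\{2k,2k+1\}$ of the right parity. Moreover $2^{-P-1}\binom P{(P-\ell)/2}\sim g_k(\ell)$, with a Gaussian upper bound. Choosing the root gives a factor $\ell$.

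For a fixed power of $M$, gluings with a vertex of degree above $3$ vanish in the limit. The others give Riemann sums for the terms of $\mathcal I$. All terms are positive, and halving $M$ with the $k$'s fixed keeps the total bounded. So the terms with $M^{-r}$ add up to $O(2^{-r})$, and dominated convergence applies. \qed

The trace $D(s)$ is a sum over closed words of $e^{-\kappa\ell}\tr\rho_0(w)/(2\sinh(\ell/2))$, with a coefficient. Apart from cutoffs, this coefficient is $2\log(j+x)$, where $j$ is the last run and $x$ is the attracting fixed point. Its sum over the rotations of a word is $\ell$. Let $X(\alpha)$ be obtained from $D$ by replacing $e^{-\kappa\ell}$ with $g_{\alpha T^2}(\ell)$. After averaging over rotations, its coefficients lie between $0$ and
$$\frac{\ell\,g_{\alpha T^2}(\ell)}{2k\sinh(\ell/2)},$$
with equality if the cost is below $1$ and $k\le k_*$. As $\ell\ge ck$, the sum $X(\alpha)$ is admissible.

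\begin{Lm}\label{limit} $\E\prod_{i\le p}\tilde X(\alpha_i)\to\mathcal I(\alpha_1,\dots,\alpha_p)$.
\end{Lm}

\Pf By the proof of Theorem \ref{walks}, we may discard tuples with ports, defective vertices, extra phantoms, or circles of multiplicity $1$. Circles of multiplicity at least $3$ are negligible as well, since $\ell g_{\alpha T^2}(\ell)\le C\ell/T$. What remains is a diagram, with a cyclic order at each vertex and a word on each edge. All its links are real.

A primitive cyclic word has $1+o(1)$ expected embeddings. By the prime geodesic theorem for the modular surface, these words have density $e^\ell d\ell/\ell$. So the circles give the stated factors. By (\ref{final}), we may now fix the cubic part of the diagram, with $2r$ vertices and $3r$ edges. Its expected number of embeddings is $(1+o(1))N^{-r}$.

By (\ref{vertex}), we may keep the end runs bounded. We may also assume that every edge and circle has at least $\log^2n$ turns. The graph is then good. Indeed, apart from the length of the last run, there are $Ce^{o(k)}$ paths with $k$ runs from any half-edge, so the row and column sums in Definition 3.1 are $O(n^\delta)$. The restrictions on cost and on $k$ are negligible, because the bounds of Steps 5 and 7 include $\omega$ and the damping factor.

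The matrix of an edge word with entry sum $Q=e^{\ell/2}$ is asymptotic to $Q\,(x,1-x)^t(x',1-x')$, where $Qx$ and $Qx'$ are the sums of its first row and first column. These matrices correspond to the solutions of $(Qx)(Qx')\equiv-1\pmod Q$. By Weil's bound for Kloosterman sums, they equidistribute for the measure $\frac3{\pi^2}e^\ell\,d\ell\,dx\,dx'$.

Reversing an edge transposes its matrix. So the product of the traces of all the walks is asymptotic to $\prod e^{\ell_e}$, times a factor $1-(1-x_i)x_{i+1}$ for each corner of each vertex. Each vertex, with its two cyclic orders, therefore contributes
$$2\int_{[0,1]^3}\prod_{i\in\mathbb Z/3}\frac{dx_i}{1-(1-x_i)x_{i+1}}=2\int_0^1\frac{\log^2t}{(1-t)^2}\,dt=\frac{2\pi^2}3.$$
Here we integrated out $x_2$ and put $t=x_1(1-x_3)$. Setting $\ell_e=Tt_e$, we obtain the term of $\fD$ in $\mathcal I$, multiplied by
$$\Big[\Big(\frac{2\pi^2}3\Big)^2\Big(\frac3{\pi^2}\Big)^3\frac{T^3}{6n}\Big]^r=1.$$
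\qed

\noindent{\bf Proof of Theorem \ref{tech}(a)}:\quad By Lemmas \ref{trace}, \ref{det} and \ref{inv}, w.h.p.\ $\mu_1>1/4-\kappa_0^2$. Multiply the identity of Lemma \ref{trace} by $e^{\alpha T^2\kappa^2}/(2\pi i)$ and integrate over $\re\kappa=\kappa_0$. The term $j=0$ is odd and holomorphic in $|\re\kappa|<1/2$, so it contributes nothing. The left side becomes
$$\mathcal T(\alpha)=\sum_{j\ge1}e^{\alpha T^2(1/4-\mu_j)}.$$
On the right, $\digamma'(1/2)=\pi^2/2$ shows that $-2n\kappa\,\digamma(s)$ gives $w_\alpha+o(1)$. The sum over cusps gives $O(l\log n/T)$.

On the vertical segment of $\mathcal R$ we have $|e^{\alpha T^2\kappa^2}|\le n^{o(1)}$. So Lemma \ref{inv}(c) lets us replace $\Xi'/\Xi$ there by $D$. On the rest of the line, the Gaussian is smaller than any power of $n$. There $\Xi'/\Xi$ is polynomially bounded, by Lemma \ref{trace}. Also $\int|D|^2|d\kappa|/(1+|\kappa|^2)\le n^3$ w.h.p., because $D/n$ is admissible. Hence, on an event which does not depend on $\alpha$ and has probability tending to $1$,
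$$\mathcal T(\alpha)=w_\alpha+\tilde X(\alpha)+o(1),$$
with a deterministic bound on the error.

Choose the parameters for $2p$ factors. By Lemma \ref{limit} and Cauchy--Schwarz, removing an event of small probability does not change the limiting moments of order at most $p$. By a diagonal argument and Lemma \ref{airy}, there are events of probability tending to $1$ on which all mixed moments of the $\mathcal T(\alpha)$ converge to those of $\sum e^{\alpha a_j}$.

These are the Laplace transforms of the moment measures of the two point processes. So all joint moments of the numbers of points in half-lines $(x,\infty)$ converge. The Airy process is determined by these moments, as in \cite{So}. This proves (a). \qed

\section{Compactification}

In this section, we prove Theorem \ref{tech}(b). Write the area form of $S^C$ as $dA_C=(1-W)\,dA_O$. By the Schwarz lemma, $0\le W\le1$. The Dirichlet integral is the same for both metrics.

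The lower bound is as in \cite{SW}. By the Schwarz lemma on the discs $\{y>1\}$, the region $\{y>H\}$ has exponentially small area in $S^C$. As the systole is bounded below, normalized eigenfunctions of $S^C$ with eigenvalue at most $1$ are uniformly bounded. Using them as test functions gives $\lambda_j\ge\min(\mu_j,1)-1/n$.

For the upper bound, take the first $j+1$ normalized eigenfunctions $\psi$ of the cut-off Laplacian. Continue their constant terms as constants above $H$, and use them as test functions on $S^C$. The other Fourier terms have exponentially small mass above $H$. So it is enough to show that, w.h.p.,
\begin{equation}\label{goal}
\int_{y\le H}|\psi|^2W\,dA_O=o(T^{-2}).
\end{equation}
For constant $\psi$ this follows from Gauss--Bonnet, which gives $\int W\,dA_O=2\pi l$.

For the others, the eigenvalue $\mu$ satisfies $|\mu-1/4|\le\kappa_0^2$, by part (a). We extend $\psi$ as an eigenfunction of $\Delta$ on $S^O$. Note that $\psi\Pi=0$. Otherwise $\psi\Pi$ would be a modular Eisenstein series, with constant term proportional to $\sqrt y\,(\log y+O(1))$, and this does not satisfy the condition at $H$.

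\step{Unfolding.} Write $1-W=e^{-2\varphi}$, so that $-\Delta\varphi=W$. By Theorem \ref{known}(c), we have $W\ge(2-\delta)(1-\delta)\varphi$ outside cusp neighborhoods of bounded length. Let $\mathcal S$ be the sum over the cusps of the Eisenstein series formed from $(y/|\fa|)^{2-\delta}$. It satisfies $-\Delta\mathcal S=(2-\delta)(1-\delta)\mathcal S$, and is bounded below on these neighborhoods. The maximum principle gives $W\le C\min(1,\mathcal S)$.

At any point, at most $1+10/t$ terms of each series have $y/|\fa|>t$ \cite[Lemma 2.10]{Iw}. So the terms with $y/|\fa|<n^{-0.8}$ add up to $O(n^{-0.7})$. We unfold the remaining terms, and expand $\psi$ in Fourier series with terms $\psi_{\fa,\nu}(y)e(\nu x/|\fa|)v_{\fa,\nu}$. In this range of $y$, the terms with $|\nu|>n^{0.81}$ are exponentially small. The left side of (\ref{goal}) is thus at most
\begin{equation}\label{modes}
Cn^{-0.7}+C\sum_{\fa}\sum_{|\nu|\le n^{0.81}}\int_0^H|\psi_{\fa,\nu}|^2\min\big(1,(y/|\fa|)^{2-\delta}\big)\frac{dy}{y^2}.
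\end{equation}

\step{Poincar\'e series.} Take $\kappa=\kappa_0$. Fix $\fa,\nu$, and put $\xi=\nu/|\fa|$, $\xi_+=(|\nu|+1)/|\fa|$ and
$$f^0(z)=e(\xi z)\,v_{\fa,\nu}(1-\Pi).$$
We use the transform of \cite{BLZ},
$$\cP[f](z)=c_sy^s\int_0^1(t(1-t))^{s-1}f(tz+(1-t)\bar z)\,dt,$$
normalized by $\cP[1]=y^s$. It satisfies $\cP[f]\circ g=\cP[(g')^sf\circ g]$. Up to a bounded factor with bounded inverse, $\cP[f^0]$ is $\sqrt y\,I_\kappa(2\pi|\xi|y)f^0(x)$, or $y^sf^0$ if $\nu=0$. Put $F=\chi(\xi_+y)\cP[f^0]$.

Apply the resolvent of the cut-off Laplacian to the Poincar\'e series of $(\Delta-s(1-s))F$, and call the result $U=U_{\fa,\nu}$. Then
$$(\mu-s(1-s))\langle U,\psi\rangle=\int_0^\infty\!\!\int_0^1\big\langle(\Delta-s(1-s))F,\psi\big\rangle\frac{dx\,dy}{y^2}.$$
For $\nu\ne0$ we have $\psi_{\fa,\nu}=a\sqrt y\,K_{\kappa'}(2\pi|\xi|y)$, with $|\kappa'|\le\kappa_0$. For $\nu=0$ we have $\psi_{\fa,0}=a\sqrt y\,(1+\frac12\log(H/y)+o(1))$ on $[1/n,H]$. In both cases the right side is, up to $o(|a|)$, a Wronskian of modulus comparable to $|a|$. So the term $(\fa,\nu)$ of (\ref{modes}) is at most
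\begin{equation}\label{one}
C\,(1+|\nu|)^{\delta-2}\,\kappa_0^4\,\|U_{\fa,\nu}\|^2\log^3n.
\end{equation}

\step{From $U$ to the transfer operator.} Place $f^0$ in the copy $L$, and put $f=f^0(1-\cL^H)^{-1}$. Call a word {\em small} if $q(w)^2\le C_2\xi_+$, for a large constant $C_2$. For every other word, $\|f^0P_w\|\le Cq(w)^{-2s}$, and the cutoff in $F$ equals $1$ on the image of the domain of $\mathcal H$. Let $f^{\rm sm}$ be the sum of $f^0(P_w\otimes\rho_0(w))$ over the small words. With the subscript $L$ denoting the copy, put
$$\Psi=\cP[f_L-f^{\rm sm}_L]+\sum_w(F\circ w)\rho(w),$$
where $w=R^{j_1}\cdots L^{j_k}$ runs over the small words with $k\ge0$ even. In the fundamental domain below $H$, we claim that
\begin{equation}\label{U}
U(z)=F(z)+\sum_{j\in\mathbb Z}\Psi\Big(\frac{-1}{z+j}\Big)\rho(IL^j)-hB\,y^sf_L(0)\sigma Q_L.
\end{equation}

By meromorphic continuation, it is enough to check this for large $\re s$. There $f$ is $(1-\cL)^{-1}$ applied to the sum of $f^0$ and the constants $-\frac12hBf_R(0)Q_L$ and $-\frac12hBf_L(0)Q_R$. We use the two continued fractions of a rational, as in Lemma \ref{det}. They show that $f_R(0)Q_L=f_L(0)\sigma Q_L$. They also show that the right side of (\ref{U}) is the Poincar\'e series of $F$ plus the Eisenstein series of the vector $-hBf_L(0)\sigma Q_L$. For large $y$ its constant term is $B(y^{1-s}-hy^s)f_L(0)\sigma Q_L$, which has derivative $0$ at $H$. This proves (\ref{U}).

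The sum of $b(w)$ over the small words is $O(\xi_+^{1/2})$. So on the region used in (\ref{U}), the function $\Psi/y^s$ is bounded by
$$S=C\big(1+\xi_+^{1/2}+\|f-f^{\rm sm}\|\big),$$
and has Lipschitz constant at most $nS$. The terms with $|j|\le H^2$ give $O(S\sqrt y\log n)$. In the others we may replace $\Psi$ by $y^s|j|^{-2s}f_L(0)$. As in (\ref{V}), their sum combines with the last term of (\ref{U}) to give $O(S\sqrt y\log n)$. Hence $\|U\|^2\le CS^2\log^3n$.

\step{Conclusion.} We claim that, on the event of Lemma \ref{inv} and with $\sigma$ good, the expectation of $\sum_\fa\|f-f^{\rm sm}\|^2$ is at most $C(1+|\nu|)T^2n^{-c}$. We use the identity
$$(1-\cL^H)^{-1}=G+G\cV(1-\cL^H)^{-1}.$$
Let $f^1$ be the sum of $f^0(P_w\otimes\rho_0(w))$ over the words which are not small but become small when their last run is removed. If there are no small words, let $f^1=f^0$. Then
$$f-f^{\rm sm}=(f^1+f^{\rm sm}\cV)(1-\cL^H)^{-1}.$$
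The function $f^{\rm sm}$ is $O(\xi_+^{1/2})$ on $|z|\le n^{-0.85}$, and $\cV$ uses only its values on $|z|\le C/Y$. So the proof of (\ref{V}) applies to $f^{\rm sm}\cV$. Lemma \ref{inv} now gives
$$\|f-f^{\rm sm}\|\le\|f^1G_0\|+Tn^{-c}\big(1+\xi_+^{1/2}+\|f^1G_0\cE'\|\big).$$

For the cusps with $|\fa|\le Y/10$, we apply Lemma \ref{HS} with $A_1=Q_\nu$. For the others there are no small words, and $v_{\fa,\nu}$ lies in one of $O(1+|\nu|)$ fixed windows. We apply Lemma \ref{HS} to each of these. The empty word contributes $O(1)$ for each cusp. This proves the claim.

Summing (\ref{one}) and using Markov's inequality, we find that w.h.p.\ the sum in (\ref{modes}) is at most $\kappa_0^4T^2n^{2\delta-c}$. For small $\delta$ this is $o(T^{-2})$. This proves (\ref{goal}), and completes the proof of Theorems \ref{tech} and \ref{main}. \qed

\end{document}
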